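\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\D{\mathrm{D^b}}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\mfX{\mathfrak X}
\newcommand\Weyl{\mathfrak W}
\newcommand\g{\mathfrak g}
\newcommand\tr{\mathsf t}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Perf{Perf}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\ms{ss}
\DeclareMathOperator\Av{Av}

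\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Phases of non-abelian gauged linear sigma models]{Derived equivalences between the phases of a non-abelian gauged linear sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two weakly coupled phases of a Calabi--Yau gauged linear sigma model have equivalent categories of B-branes, for every connected reductive gauge group and every matter representation. In particular, all orbifold GIT quotients of a representation with trivial determinant are derived equivalent. For phases that are Artin stacks we construct a subcategory of B-branes that does not depend on the phase. There are two steps. We first use the gradient flow of a mirror potential to build Weyl-invariant windows for a torus, and then we deform them into windows for the non-abelian group.
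\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gauged linear sigma model (GLSM) has several phases, one for each GIT quotient of its space of matter fields. If the model is Calabi--Yau then the phases are limits of a single K\"ahler moduli space, and physics predicts that they all have the same category of B-branes. For abelian gauge groups this was explained by the grade restriction rule of Herbst, Hori and Page \cite{HHP}, and proved using `windows' \cite{Segal,HL,BFK}.

The best-known non-abelian example is the model of Hori and Tong \cite{HT}, with gauge group $\mathrm{GL}(2)$. Addington, Donovan and Segal \cite{ADS} found a window for it, and used this to prove the Pfaffian--Grassmannian equivalence. They pointed to two general problems. One is the conjecture, going back to Bondal--Orlov \cite{BO} and Kawamata \cite{Kawamata}, that birational Calabi--Yau Landau--Ginzburg models have equivalent categories of matrix factorizations. The other is to define the B-branes of a phase that is an Artin stack, where the derived category is too large.

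Here we prove the conjecture for the phases of any GLSM with connected gauge group, and we obtain a definition of B-branes along the way.

\subsection{The phases of a GLSM}

Let $G$ be a connected reductive group over $\C$, let $V$ be a representation with $\det V$ trivial, and put $\mfX=[V/G]$. Each character $\chi$ of $G$ gives open substacks
$$X_\chi^{s}\;\subset\; X_\chi\;\subset\;\mfX$$
of stable and semistable points. Stable points have finite stabilizers, so $X^s_\chi$ is an orbifold. Suppose that we also have a linear R-charge commuting with $G$, and an invariant polynomial $W$ of R-charge $2$. We write $\D(X_\chi,W)$ for the idempotent completion of the category of matrix factorizations \cite[\S2]{ADS}. We call the phase $\chi$ \emph{weakly coupled} if the critical locus of $W$ on $X_\chi$ is contained in $X^s_\chi$.

\begin{thm}\label{thm:main}
If $\chi_1$ and $\chi_2$ are weakly coupled phases then
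$$\D(X_{\chi_1},W)\cong\D(X_{\chi_2},W).$$
\end{thm}

Taking $W=0$ gives the following case of the Bondal--Orlov--Kawamata conjecture.

\begin{cor}
If $X_{\chi_1}$ and $X_{\chi_2}$ are Deligne--Mumford then $\D(X_{\chi_1})\cong\D(X_{\chi_2})$.
\end{cor}

Both results come from a statement about all phases. As in \cite{SVdB}, call $V$ \emph{generic} if, outside a subset of codimension two, every point has a closed orbit and a trivial stabilizer. This can always be arranged by adding massive fields.

\begin{thm}\label{thm:windows}
Let $V$ be generic. There are semiorthogonal components $\cG_\chi\subset\D(\mfX)$, one for each character $\chi$, with the following properties.
\begin{enumerate}
\item Any two of them are related by mutations, and so are equivalent as $\C[V]^G$-linear categories.
\item Restriction embeds $\cG_\chi$ fully faithfully into $\D(X_\chi)$, with a right adjoint.
\item Every object in the right orthogonal of the image vanishes on $X^s_\chi$.
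\end{enumerate}
\end{thm}

So the image of $\cG_\chi$ is a category of B-branes for $X_\chi$. It is independent of $\chi$, and it differs from the derived category only along the strictly semistable locus.

\subsection{Outline of proof}

For a torus one joins two phases by a generic path and crosses one wall at a time. For a non-abelian group the path must be fixed by the Weyl group, so it can meet many walls at once. We deal with this in two steps.

\begin{enumerate}
\item Take a torus $T$ acting on a vector space $U$, with a finite symmetry group. We regard $\D([U/T])$ as a category of sheaves on a real manifold, and cut it into pieces along the gradient flow of a holomorphic function $F_t$. Here $t$ is the complexified K\"ahler parameter. The construction respects all symmetries, and the piece attached to the critical value $0$ changes only by mutations as $t$ varies. This is Section~\ref{sect:abelian}.

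\item Now let $T\subset G$ be a maximal torus, and let $U$ be $V$ together with three copies of each root. We show that every symmetric semiorthogonal decomposition of $\D([U/T])$ induces one of $\D(\mfX)$. To get from one category to the other we quantize, pass to a subcategory, change the cohomological grading, and deform once more. This is Section~\ref{sect:nonabelian}.
\end{enumerate}

\begin{rem}
The general theory of \cite{HL,BFK} gives an equivalence when the unstable strata on the two sides of a wall pair off. \v Spenko--Van den Bergh \cite{SVdB} and Halpern-Leistner--Sam \cite{HLS} treat quasi-symmetric representations, whose weights sum to zero along every line; see \cite{BPT} for an extension to stacks. Even the Hori--Tong model is not quasi-symmetric. Outside these settings, the windows we know of were found for particular models, as in \cite{ADS,RS,EHKR,KRS}, or for groups of rank two \cite{HLK}.
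\end{rem}

\begin{rem}
Our $F_t$ is the Hori--Vafa mirror \cite{HV}, with its linear constraint replaced by a quadratic term. That critical values of a mirror should govern toric decompositions is the theme of \cite{BDFKK}; see also \cite{Fan} for symmetric exceptional collections on toric Fano varieties. Treating the roots as extra matter is familiar from physics \cite{HV,GS}, and the second step can be seen as a categorical relative of Martin's formula \cite{Martin}.
\end{rem}

\section{Semiorthogonal decompositions}\label{sect:sod}

This section collects the formal tools. All categories are dg-enhanced, subcategories are thick, and $\Hom$ includes all degrees. In $\la\cA,\cB\ra$ we have $\Hom(\cB,\cA)=0$. A decomposition is automatically linear over any ring that acts centrally, so it preserves supports over that ring.

\subsection{Blocks}

By a \emph{block} we mean the middle term of a decomposition $\la\cA,\cB,\cA'\ra$. We write $\cB'\to\cB$ if the ambient category has two decompositions
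$$\la\cA,\cR,\cB,\cA'\ra=\la\cA,\cB',\cR,\cA'\ra .$$
Each $b'\in\cB'$ then lies in a triangle $b\to b'\to r$ with $b\in\cB$ and $r\in\cR$, and $b'\mapsto b$ is an equivalence. Two blocks are \emph{linked} if they are joined by a chain of such arrows, pointing either way.

Now consider any representation $V$ of a reductive group $G$, with a character $\chi$. A block of $\D([V/G])$ is \emph{bounded} if it lies in the subcategory $\la P\ra$ generated by the vector bundles attached to a finite set $P$ of representations. A chain $\cM\otimes\chi\to\dots\to\cM$ gives an autoequivalence $\mathsf a$ of $\cM$ and triangles
$$\mathsf a(w)\to w\otimes\chi\to\mathsf c(w),\qquad w\in\cM .$$
We call $\cM$ \emph{$\chi$-positive} if there is such a chain for which
\begin{equation}\label{eq:positive}
\Hom(\cM,\mathsf c(w)\otimes\chi^k)=0
\end{equation}
for all $w\in\cM$ and all $k\ge0$.

\begin{lem}\label{lem:restrict}
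Given $P$ and $\chi$, there is a $k_1$ with the following property. If $\cM\subset\la P\ra$ satisfies \eqref{eq:positive} for $0\le k\le k_1$, then it is $\chi$-positive, and the restriction $\cM\to\D(X_\chi)$ is fully faithful.
\end{lem}
\begin{proof}
Let $\pi\colon X_\chi\to\bar X$ be the good moduli space. Some $\chi^d$ descends to $\bar X$ and embeds it in a projective space $\mathbb P^e$ over $\C[V]^G$. By Serre's theorem there is a $k_0$ such that $\Hom(E,E'\otimes\chi^k)$ is unchanged by restriction to $X_\chi$, for all $E,E'\in\la P\ra$ and $k\ge k_0$. Put $k_1=k_0+d(e+2)$.

For $w,w'\in\cM$ and any $j$, the complex $\pi_*\mathcal Hom(w',\mathsf c(w)\otimes\chi^j)$ has $e+1$ consecutive twists with no cohomology, so it is zero. Since $\mathsf c(w)$ is built from $\cM$ and $\cM\otimes\chi$, it must vanish on $X_\chi$. This gives \eqref{eq:positive} for every $k\ge k_0$. For such $k$ we now have
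$$\Hom(w',\mathsf a^kw)=\Hom(w',w\otimes\chi^k)=\Hom_{X_\chi}(w',w\otimes\chi^k)=\Hom_{X_\chi}(w',\mathsf a^kw),$$
and $\mathsf a^k$ is essentially surjective.
\end{proof}

\subsection{Rigidity and deformation}

The next two lemmas are versions of a well-known principle, that decompositions are rigid and unobstructed; compare \cite{KO}.

\begin{lem}\label{lem:rigid}
Let $\cA$ be a dg-category with countably many objects, and with an extra grading in which each degree of each $\Hom$ is finite-dimensional. Let a connected algebraic group $H$ act on $\cA$, preserving the grading. Then every graded decomposition of $\Perf\cA$ is $H$-invariant.
\end{lem}
\begin{proof}
We may assume that there are two components. If $E,E'$ are graded and $\Hom(E,E')=0$, then each degree of $\Hom(hE,E')$ is the fibre of a perfect complex on $H$ that vanishes at the identity. The components have countably many generators, so a very general $h$ and its inverse preserve them. Such elements generate $H$.
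\end{proof}

Recall also that a decomposition invariant under a reductive group induces one of the equivariant category \cite{Elagin}.

Now let $\cA$ be a dg-category with an exhaustive increasing filtration indexed by $\Z_{\ge0}$. Let $\tilde\cA$ be its Rees category. This is non-negatively graded and linear over $\C[\hbar]$, with fibres $\gr\cA$ at $\hbar=0$ and $\cA$ at $\hbar=1$.

\begin{lem}\label{lem:deform}
Let $\la\cB_1,\dots,\cB_m\ra$ be a graded decomposition of $\Perf(\gr\cA)$. The subcategories $\{E: E/\hbar\in\cB_i\}$ form a decomposition of the category of graded perfect $\tilde\cA$-modules, and setting $\hbar=1$ gives a decomposition of $\Perf\cA$. Moreover, for graded perfect $E$ and $E'$:
\begin{enumerate}
\item if $\Hom(E/\hbar,E'/\hbar)=0$ then $\Hom(E,E')=0$;
\item if a central element $f$ of degree zero is nilpotent on $E/\hbar$, then it is nilpotent on $E$.
\end{enumerate}
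\end{lem}
\begin{proof}
The grading on $\Hom(E,E')$ is bounded below, which gives (1), and hence semiorthogonality. For (2), write $f^N=\hbar\phi$. Then $\phi$ has negative degree, so it is nilpotent.

For generation we may assume $m=2$. The graded objects of $\cB_2$ are compact as $\tilde\cA$-modules. Let $E_2\to E$ be the right projection to the localizing subcategory that they generate. Then $E_2/\hbar$ is a colimit of objects of $\cB_2$, and the reduction of the cone is right orthogonal to $\cB_2$. So modulo $\hbar$ we recover the decomposition of $E/\hbar$. As $E$ is $\hbar$-adically complete, we may replace $E_2$ by its completion. This is bounded below in the grading, and it has perfect reduction. It is therefore perfect, by graded Nakayama and induction on the number of degrees in which it has generators.
\end{proof}

\section{The abelian side}\label{sect:abelian}

Let $T$ be a torus with character lattice $M$. Let $U$ be a representation whose coordinates have weights $\beta_1,\dots,\beta_n$. We assume that the $\beta_i$ generate $M$, and that $\sum\beta_i=0$. Let $\Weyl$ be a finite group acting on $M$ and preserving the multiset of weights. A decomposition of $\D([U/T])$ is \emph{symmetric} if it is invariant under every linear automorphism of $U$ that permutes the weight spaces according to an element of $\Weyl$. In this section, all blocks and arrows are required to come from symmetric decompositions.

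\begin{thm}\label{thm:abelian}
There are bounded blocks $\cB_\chi\subset\cM_\chi\subset\D([U/T])$, for $\chi\in M^\Weyl$, such that:
\begin{enumerate}
\item the $\cB_\chi$ are all linked to each other, and to a block whose support is all of $U$;
\item $\cM_\chi$ is $\chi$-positive.
\end{enumerate}
\end{thm}

\subsection{The mirror potential}

Let $K$ be the kernel of $\beta\colon\Z^n\to M$, and put $Q=\R^n/2\pi K$. On $T^*Q$ we use the complex coordinates $y=p+\mathrm ix$, where $x$ is the base coordinate. Choose a $\Weyl$-invariant inner product on $M_\R$ and extend it bilinearly to $M_\C$. The compact sets $Q_r=\{|\beta x|\le r\}$ exhaust $Q$. For $t\in M_\C^\Weyl$ define
$$Y_i=\eps_0e^{y_i},\qquad \sigma=\beta y-t,\qquad F=F_t=\sum Y_i+\tfrac12\la\sigma,\sigma\ra .$$
The constant $\eps_0>0$ will be chosen in Lemma~\ref{lem:support}. Write $\sigma=\tau+\mathrm i\lambda$, and $\sigma_i=\la\beta_i,\sigma\ra$, and similarly $\tau_i,\lambda_i$. Then $\partial F/\partial y_i=Y_i+\sigma_i$.

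Both $F$ and $\nabla F$ are functions of $(Y,\sigma)$. Let $C_t$ be the closure of the image of $T^*Q$ in $(Y,\sigma)$-space; it does not depend on $\eps_0$. We say that $(Y,\sigma)$ lies over $Q_r$ if $|\Im(\sigma+t)|\le r$. Over $Q_r$, and where $\Re F\le C_0$, there are positive constants with
\begin{equation}\label{eq:coercive}
|\nabla F|\ge c\,(|\Re F|+|\sigma|^2)-C .
\end{equation}
Indeed $\lambda$ is bounded, so one of the $\Re Y_i$ has to be this negative.

We need to include critical points at infinity. Call $(Y,\sigma)$ \emph{critical}, and write $(Y,\sigma)\in\Sigma_t$, if $Y_i=-\sigma_i$ for all $i$ and
\begin{equation}\label{eq:bethe}
\sigma+t\equiv\sum_{\sigma_i\ne0}\beta_i\log(-\sigma_i)\quad\text{modulo}\quad 2\pi\mathrm iM+\sum_{\sigma_i=0}\C\beta_i .
\end{equation}
At such a point $F=\frac12\la\sigma,\sigma\ra$. Call $t$ \emph{good} if $0$ is not a limit of non-zero critical values of $F_{t'}$ with $t'\to t$.

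\begin{lem}\label{lem:critical}\
\begin{enumerate}
\item Take a convergent sequence of points of $C_{t_k}\cup\Sigma_{t_k}$ along which $\nabla F\to0$. If $t_k\to t$, or if $t_k=t+\zeta_k\chi$ with $\Re\zeta_k\to\infty$, then the limit lies in $\Sigma_t$.
\item On $\Sigma_t$ we have $|\tau|^2+\la\Re t,\tau\ra\le C+C|\tau|\log(2+|\sigma|)$, with $C$ independent of $t$.
\item Along an arc of critical points on which the same $\sigma_i$ vanish, $dF=-\la\sigma,dt\ra$.
\item For fixed $t$, the critical points over $Q_r$ form a compact set on which $F$ takes finitely many values. So do the critical points with $\Re F\ge-C$.
\item The good parameters form a connected dense open set.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), work modulo the span of those $\beta_i$ for which $\sigma_i\to0$. The image of $M$ is discrete and the remaining $Y_i$ have non-zero limits, so we can pass to the limit. In the second case the real part forces $\chi$ to lie in that span.

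For (2), pair the real part of \eqref{eq:bethe} with $\tau$. The right-hand side becomes $\sum\tau_i\log|\sigma_i|$, and $|\tau_i|\le|\sigma_i|$. For (3), differentiate \eqref{eq:bethe}, pair with $\sigma$, and use $\sum\sigma_i=0$.

Compactness in (4) follows from (1) and (2). For bounded $(t,\sigma)$, equation \eqref{eq:bethe} is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, so its solution set has a finite stratification by connected manifolds \cite{vdDM}. Now (3) gives finiteness. It also shows that the critical values are holomorphic functions of $t$ on the open cells of a stratification of the parameter space. If the parameters that are not good contained a real hypersurface, then one of these non-zero functions would tend to $0$ along a piece of it, which is impossible. So they form a closed set of real codimension at least two.
\end{proof}

\subsection{The gradient flow}

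Our convention is that a Hamiltonian $H$ acts on $T^*Q\times\R_s$ by
$$\dot x=-\partial_pH,\qquad\dot p=\partial_xH,\qquad\dot s=H+p\cdot\dot x .$$
So $\Im F$ generates the gradient flow of $\Re F$.

\begin{defn}
A \emph{cut} is a function $g=\Im F-\eta$, where $\eta$ is a smooth function of $(Y,\sigma)$ whose gradient in $y$ satisfies $\sup|\nabla\eta|<1$. It is \emph{regular over $Q_r$} if $|\nabla\eta|<|\nabla F|$ at each point of $C_t\cap\{g=0\}$ over $Q_r$. It is \emph{regular} if this holds for all $r$. We call the flow of $g$ \emph{upstream}, and the flow of $-g$ \emph{downstream}.
\end{defn}

Suppose that $g$ is regular over $Q_r$, and fix $C_0$. By \eqref{eq:coercive} and compactness there are $\delta,C_1>0$ such that, along the downstream flow over $Q_r$ with time parameter $u$,
\begin{equation}\label{eq:lyapunov}
-\frac{d}{du}\Re F\ge\delta|\nabla F|^2\qquad\text{and}\qquad|\nabla F|\ge\delta(1+|\Re F|+|\sigma|^2)
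\end{equation}
throughout the set
\begin{equation}\label{eq:safe}
\{|g|\le\delta,\ \Re F\le C_0\}\cup\{\Re F\le-C_1\}.
\end{equation}
These constants, and those derived from them below, are uniform under small changes of $t$ and $\eta$. This includes adding a small multiple of $|\sigma|_+=(1+|\sigma|^2)^{1/2}$ to $\eta$.

We first control the motion in the base. We use the perceptron cycling theorem \cite{BL}: given a finite set of vectors and a constant $C$, there is a $D$ such that any sequence $\mu_{k+1}=\mu_k+v_k$, with $v_k$ in the set and $\la v_k,\mu_k\ra\le C$, satisfies $|\mu_k|\le|\mu_0|+D$.

For $P\subset M$, let $Q_P\subset Q$ be the interior of the union of the cubes $2\pi m+[-\pi,\pi]^n$ with $\beta m\in P$.

\begin{lem}\label{lem:confine}
Fix a bound on $\Im t$. The following hold uniformly in $\Re t$ and in the cut.
\begin{enumerate}
\item There is a constant $D$ with this property. Suppose that the $x$-velocity of a path is a non-negative multiple of the downstream one, up to an error of total length less than $1$. If the path ends over $Q_r$, then it lies over $Q_{r+D}$.
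\item Every finite subset of $M$ lies in a finite set $P$ such that no downstream trajectory enters $T^*Q_P$. We call such a set \emph{closed}.
\end{enumerate}
\end{lem}
\begin{proof}
Reverse time, so that $\dot x_i$ is a non-negative multiple of $-\Im Y_i-\lambda_i+\partial_{p_i}\eta$, plus the error. To climb from one multiple of $2\pi$ to the next, $x_i$ must cross an interval of length $\pi$ on which $\Im Y_i\ge0$. So $\lambda_i\le1$ at some instant of the climb, and at that instant we add $1$ to a counter $m_i$. Treat descents in the opposite way. With suitable initial values, $x-2\pi m$ is bounded by an absolute constant. Hence every step $\pm\beta_i$ taken by $\beta m$ satisfies $\la\pm\beta_i,\beta m\ra\le C$, and (1) follows from the cycling theorem.

For (2), close up the given set under these steps, with $C$ large. The result is finite, again by the cycling theorem. On a face $x_i\equiv\pi$ we have $\Im Y_i=0$. So an upstream trajectory can reach a face of a cube only if the step across that face is allowed, and it cannot leave $Q_P$.
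\end{proof}

Next we control the motion in the fibres. Put $S_i=|Y_i|+\Re Y_i$, and
$$\cZ_C=\{p_i\ge-C\text{ and }S_i\le C\text{ for all }i\}.$$
On $\cZ_C$, if $p_i$ is large then $x_i$ is close to $\pi$ modulo $2\pi$. Over $Q_r$, the function $\Re F$ is proper and bounded above on $\cZ_C$. We always take $C_0$ to be such a bound.

\begin{lem}\label{lem:flow}
Let $g$ be regular over $Q_r$. Given $C$, there are $u_0$ and $C'$ with this property. Any downstream trajectory over $Q_r$ that starts in $\cZ_C$ and in the set \eqref{eq:safe} lasts for time at most $u_0$, stays in $\cZ_{C'}$, and has $\int|p|\,|dx|\le C'$.
\end{lem}
\begin{proof}
The equation is $\dot y_i=-\bar Y_i+v_i$, with $|v|=O(|\sigma|_+)$. Put $\rho=1+C_0-\Re F$. By \eqref{eq:lyapunov} we have $du=O(d\rho/|\nabla F|^2)$, and both $\rho$ and $|v|^2$ are $O(|\nabla F|)$. So $\int\rho^a\,du$ is bounded for each $a<1$, and $\int|v|\,du$ is bounded, and $\int|v|^2du=O(\log\rho)$. In particular the time is bounded. Since $\dot p_i\ge-|Y_i|-|v|$, each $p_i$ is bounded below.

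A direct computation gives $|\nabla S_i|^2=2|Y_i|S_i$, and
$$\dot S_i\le-|Y_i|S_i+(2|Y_i|S_i)^{1/2}|v|\le\tfrac12|v|^2 .$$
So $S_i=O(1+\log\rho)$. Now $\sum|Y_i|\le\sum S_i-\Re F+\frac12|\tau|^2$, and $|\tau|=O(1+\max_i|p_i|)$. It follows that $|Y|=O(\rho)$, so $p$ and $v$ are $O(1+\log\rho)$. Then $\int|v|^2du$ is in fact bounded, and so is $S_i$. Finally $|\dot x_i|\le(2|Y_i|S_i)^{1/2}+|v|=O(\rho^{1/2})$, which bounds $\int|p|\,|dx|$.
\end{proof}

To act on sheaves we need compact supports. We use Hamiltonians
\begin{equation}\label{eq:hamiltonian}
H=h(g)\,b(|p|/R)\,b(|\beta x|/R),
\end{equation}
where $h$ is bounded and non-increasing, and $b\ge0$ is a non-increasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lem}\label{lem:escape}
Let $g$ be regular over $Q_{r+D}$. Suppose that $R$ is large in terms of $g$, $r$ and $C$, and that $\sup|h|/R$ is small. Take a time-one trajectory of $H$ that starts in $\cZ_C$ and ends over $Q_r$, and suppose that its initial point lies in \eqref{eq:safe} or has $h'(g)=0$. Then either it is a downstream trajectory of duration $|h'(g)|\le u_0$, or it ends with $p_i\ge R/2n$ and $x_i$ within $1$ of $\pi$, for some $i$.
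\end{lem}
\begin{proof}
The cut-off in $p$ adds $O(\sup|h|/R)$ to $\dot x$, so Lemma~\ref{lem:confine} applies, and the cut-off in $x$ is never met. Lemma~\ref{lem:flow} applies while $|p|<R$. At the first time when $|p|\ge R$, if there is one, we are in $\cZ_{C'}$. So some $p_i\ge R/2n$, and $x_i$ is very close to $\pi$. The point moves only while $|p|\le2R$, where $v=O(R)$ is negligible compared with $Y_i$. Thus $p_i$ keeps increasing and $x_i$ stays near $\pi$.
\end{proof}

\subsection{Cutting sheaves}

Let $\cD$ be the unbounded derived category of quasi-coherent sheaves on $[U/T]$. An object is a $K$-periodic functor from the poset $\Z^n$ to complexes. So $\cD$ is the category of sheaves on $Q$ whose microsupport lies in
$$\Lambda=\{(x,\xi):\ \xi_i\le0,\text{ and }\xi_i=0\text{ unless }x_i\equiv\pi\}.$$
The stalk at $2\pi m$ is the weight space $E_{\beta m}$. This is the simplest case of the coherent--constructible correspondence \cite{FLTZ}. We say that $E$ \emph{vanishes on $P$} if $E_\mu=0$ for all $\mu\in P$.

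We also use Tamarkin's category \cite{Tamarkin}, consisting of the sheaves $\cE$ on $Q\times\R_s$ that are fixed by convolution with $\C_{[0,\infty)}$. Let $\ms(\cE)\subset T^*Q\times\R$ be the set of points $(x,p,s)$ such that $ds-p\,dx$ lies in the microsupport. Where this set is empty $\cE$ is locally constant in $s$, and if that holds for all $s<s_0$ then $\cE$ vanishes there. There are natural maps from $\cE$ to its positive translates in $s$, and $\cE$ is \emph{torsion} if one of them is zero. We need four standard facts.
\begin{itemize}
\item[(a)] The microsupport of a product, or of a sequential colimit, lies in the closure of the union of the microsupports \cite{KS,GV}.
\item[(b)] If $\ms(\cE)$ lies locally in a smooth hypersurface $\{g=0\}$, then it is locally invariant under the flow of $g$. This is involutivity \cite[\S6.5]{KS}.
\item[(c)] A compactly supported Hamiltonian $H$ gives an autoequivalence $\Phi_H$, which moves $\ms$ by the time-one flow. The map from $\cE$ to a large translate factors through a translate of $\Phi_H\cE$ \cite{GKS,Tamarkin}.
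\item[(d)] The inclusion of the objects with $\ms\subset\{g\ge0\}$ has a left adjoint $\Pi_g$. It is the colimit of $\Phi_{H_k}$, for any increasing cofinal sequence of Hamiltonians compactly supported in $\{g<0\}$. The fibre of $\cE\to\Pi_g\cE$ has $\ms\subset\{g\le0\}$ \cite{KSZ}.
\end{itemize}

Call $\cE$ \emph{tame} if, over each $Q_r$, the set $\ms(\cE)$ lies in $\cZ_C\times[-C,C]$ for some $C$. Locally on $Q$, a tame object is zero for $s\ll0$, and is the pullback of a sheaf $\cE_\infty$ for $s\gg0$. We call $\cE$ a \emph{model} of $\cE_\infty$.

We claim that $\cE_\infty\in\cD$. The directions at infinity of $\cZ_C$ give covectors in $\Lambda$. So near a covector of $Q$ outside $\Lambda$, the microsupport of $\cE$ has no $ds$-component. By involutivity it is invariant under translation in $s$ there, and hence empty. Conversely, each $E\in\cD$ has the \emph{standard model} $E\boxtimes\C_{[0,\infty)}$.

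\begin{lem}\label{lem:tame}
Let $\cE$ be tame, and let $g$ be regular over $Q_{r+D+1}$. Then $\Pi_g\cE$ is tame over $Q_r$, with a constant that depends on $\cE$ only through its tameness constants. Each point of $\ms(\Pi_g\cE)$ over $Q_r$ lies in $\ms(\cE)$, or projects to a point of $\{g=0\}$ downstream of $\ms(\cE)$.
\end{lem}
\begin{proof}
In (d), take $H_k$ of the form \eqref{eq:hamiltonian} with $R_k/k\to\infty$. Choose $h_k$ supported in $(-\infty,0)$ and equal to $k$ on $(-\infty,-1/k]$, with $|h_k'|\ge k/2$ wherever $1\le h_k\le k-1$. By (a) and (c), a point of $\ms(\Pi_g\cE)$ is a limit of endpoints of $H_k$-trajectories that start on $\ms(\cE)$, with $k\to\infty$.

These endpoints are bounded, so we are in the first case of Lemma~\ref{lem:escape}. Thus $|h_k'(g)|\le u_0$, which forces $h_k(g)\le1$ or $h_k(g)\ge k-1$. The change in $s$ is $h_k(g)+\int p\,dx$, so Lemma~\ref{lem:flow} excludes the second possibility and gives the required bounds in the first.
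\end{proof}

Apply $\Pi_g$ to the standard model and take $s\gg0$. For regular $g$ this gives a functorial triangle
$$\tr^-_gE\to E\to\tr^+_gE$$
in $\cD$. Let $\cD^\pm_g\subset\cD$ consist of the objects that have a model with $\ms\subset\{\pm g\ge0\}$.

\begin{prop}\label{prop:cut}
If $g$ is regular then $\cD=\la\cD_g^+,\cD_g^-\ra$, with projections $\tr^\pm_g$. Both pieces are closed under sums and products. If $P$ is closed and $E$ vanishes on $P$, then so do $\tr^\pm_gE$.
\end{prop}
\begin{proof}
First we check that $\tr^+_gE$ can be computed from any model $\cE$. By Lemma~\ref{lem:confine} and (d), the restriction of $\Pi_g\cE$ to $Q_r$ depends only on the restriction of $\cE$ to a larger compact set. Over that set, both $\cE$ and the standard model map to $E\boxtimes\C_{[s_0,\infty)}$ for large $s_0$. The fibres have compact support, so they are torsion. Their images under $\Pi_g$ are then torsion too, and contribute nothing for $s\gg0$.

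It follows that $\tr^-_g$ kills $\cD^+_g$. If $\ms(\cE)\subset\{g\le0\}$, then $\ms(\Pi_g\cE)$ lies in $\{g=0\}$, so by (b) it is invariant under the upstream flow. This flow stays over a compact set and increases $\Re F$ at a definite rate. Tameness then forces $\Pi_g\cE=0$. So $\tr^+_g$ kills $\cD^-_g$, and functoriality of the triangle gives $\Hom(\cD^-_g,\cD^+_g)=0$.

The models of $\tr^\pm_gE$ are tame uniformly in $E$, so we can take their sums and products. The last claim follows from Lemmas~\ref{lem:confine}(2) and~\ref{lem:tame}.
\end{proof}

Below, a \emph{family} of cuts is a path in which $t$ varies, and $\eta$ is a varying constant plus a smoothly varying function supported in a fixed compact set.

\begin{lem}\label{lem:isotopy}
For each closed $P$ there is an $r(P)$, independent of $\Re t$, with this property. If two regular cuts are joined by a family that is regular over $Q_{r(P)}$, then they induce the same decomposition of the quotient of $\cD$ by the objects vanishing on $P$.
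\end{lem}
\begin{proof}
For $r(P)$ large, Lemma~\ref{lem:tame} lets us define the weight spaces $(\tr^+_gE)_\mu$, for $\mu\in P$, at every point of the family. It is enough to show that they are locally constant, as objects under $E_\mu$.

Fix $g$ in the family and $\eps>0$, and put $g^\pm=g\pm\eps|\sigma|_+$. A nearby cut $g'$ lies between $g^-$ and $g^+$. Let $\cE$ be the fibre of $\Pi_{g^+}\to\Pi_{g'}$, evaluated on the standard model. It is tame over a large compact set, uniformly in $\eps$, and $\ms(\cE)\subset\{|g|\le\eps|\sigma|_+\}$. So if $\eps$ is small, each point of $\ms(\cE)$ either has $|g|\le\delta$, or has $\Re F$ as negative as we like.

Now apply $\Phi_H$, with $H$ as in \eqref{eq:hamiltonian} and $h'<-u_0$ on $[-\delta,\delta]$. By Lemmas~\ref{lem:flow} and~\ref{lem:escape}, every point of $\ms(\Phi_H\cE)$ over $Q_P$ has some $x_i$ within $1$ of $\pi$. So $\Phi_H\cE$ vanishes near the lattice points of $Q_P$. By (c), the same holds for $\cE_\infty$.
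\end{proof}

\subsection{Blocks from cuts}

From now on all cuts will be built from $F$ and the norm $|(Y,\sigma)|$.

By Proposition~\ref{prop:cut}, the inclusion of $\cD^-_g$ has a left adjoint, and a right adjoint that preserves sums. So both the inclusion and its left adjoint preserve compact objects. Hence $\la\cD^-_g,{}^\perp\cD^-_g\ra$ restricts to a decomposition of $\D([U/T])$.

This decomposition is symmetric. It is invariant under the relevant permutations of coordinates, because $g$ is. It is equivariant for $(\C^*)^n$, because $\Pi_g$ commutes with tensoring by local systems on $Q$. Lemma~\ref{lem:rigid} then gives invariance under the general linear groups of the weight spaces.

Let $g$ and $g+\phi$ be regular, where $\phi\ge0$ is a compactly supported function of $(Y,\sigma)$. We obtain a block
$$\cB(g,\phi)=\cD^-_g\cap{}^\perp\cD^-_{g+\phi}\cap\D([U/T]).$$
Its right orthogonal in $\cD$ is $\la\cD^+_g,\cD^-_{g+\phi}\ra$, the kernel of the idempotent functor $\tr^-_g\tr^+_{g+\phi}$.

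Suppose that $P$ is closed and that $\phi$ is supported over $Q_P$. If $E$ vanishes on $P$, then the model of $\tr^-_gE$ has no microsupport over $Q_P$, so $\tr^-_gE\in\cD^-_{g+\phi}$. Thus the kernel contains every such $E$. This has two consequences. Firstly,
\begin{equation}\label{eq:bounded}
\cB(g,\phi)\subset\la P\ra .
\end{equation}
Secondly, by Lemma~\ref{lem:isotopy}, the block is unchanged when $g$ and $g+\phi$ move in families that are regular over $Q_{r(P)}$.

Call a cut \emph{flat} if $\eta$ is constant outside a compact set, is locally constant near $\Sigma_t$, and has $|\nabla\eta|\le\kappa|\nabla F|$ for some $\kappa<1$. A flat cut is regular over $Q_r$ provided that it is non-zero on the critical points over $Q_r$. In particular it becomes regular when we add a generic constant.

\begin{lem}\label{lem:cross}
Let $g$ and $g+\phi$ be flat, with $\phi$ supported in $\{|\Re F|<a\}$ and over $Q_P$. Suppose that every critical point over $Q_{r(P)}$ at which one of them vanishes has $|\Re F|>a$. Then for small generic $\eps>0$ there is an arrow
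$$\cB(g+\eps,\phi)\to\cB(g-\eps,\phi),$$
with $\cR\subset\cD^-_{g-\eps+\phi}$.
\end{lem}
\begin{proof}
Consider first four regular cuts $f$, $f+\phi_1$, $f+\phi_2$ and $f+\phi_1+\phi_2$, where $\phi_1$ is supported in $\{\Re F<b\}$ and $\phi_2$ in $\{\Re F>b\}$. We claim that
$$\cD^-_f\cap\cD^+_{f+\phi_1}=\cD^-_{f+\phi_2}\cap\cD^+_{f+\phi_2+\phi_1}.$$
An object on either side has a model whose $\ms$ lies between the two cuts. These cuts coincide on $\{\Re F>b\}$, so by (b) and tameness the model has no microsupport there. Elsewhere $\phi_2=0$, which proves the claim. Taking left orthogonals gives
\begin{equation}\label{eq:diamond}
\cB(f+\phi_1,\phi_2)=\cB(f,\phi_2).
\end{equation}
With this block as $\cR$ we get an arrow $\cB(f+\phi_2,\phi_1)\to\cB(f,\phi_1)$.

By Lemma~\ref{lem:critical}(4), the real parts of the critical values form a discrete set. So we can choose compactly supported bump functions $\psi_L$ in $\{\Re F<-a\}$ and $\psi_R$ in $\{\Re F>a\}$, locally constant near $\Sigma_t$, whose sum is $1$ at the critical points in the statement. Adding $2\eps\psi_L$ to $g-\eps$ does not change our block, by \eqref{eq:diamond}. Adding $2\eps\psi_R$ then changes it by an arrow. Finally, the straight line from $g-\eps+2\eps(\psi_L+\psi_R)$ to $g+\eps$ is regular over $Q_{r(P)}$, with or without $\phi$.
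\end{proof}

\subsection{The central block}

Given $t$, choose $a>0$ such that no critical value has modulus in $(0,2a]$. Choose $A>0$ larger than the norm of every critical point with $F=0$. Let $\psi$ be a bump function, compactly supported in $\{|F|<a\}$, and equal to $1$ where $|F|\le a/2$ and $|(Y,\sigma)|\le A$. For small generic $c\in(0,a/2)$ put
\begin{equation}\label{eq:central}
g=\Im F-c,\qquad\phi=2c\psi .
\end{equation}
Both $g$ and $g+\phi$ are flat and regular. We call $\cB(g,\phi)$ a \emph{central block} at $t$.

\begin{lem}\label{lem:linked}
All central blocks at good parameters are linked.
\end{lem}
\begin{proof}
Fix $t$ and let $c$ decrease. Regularity over $Q_{r(P)}$ fails only finitely often, and each time Lemma~\ref{lem:cross} applies. Once $c$ is small enough we can interpolate linearly between two choices of $\psi$. So the central blocks at $t$ are linked. If $t$ is good, then the same data, with $c$ perturbed, define the same central block at every nearby parameter. Now use Lemma~\ref{lem:critical}(5).
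\end{proof}

\begin{lem}\label{lem:support}
For a suitable $\eps_0$, some central block at a good parameter is supported on all of $U$.
\end{lem}
\begin{proof}
Take a good $t$ with $\Im t=\beta x^0$, where each $|x_i^0|<\pi/2$. Fix the data \eqref{eq:central}; they do not depend on $\eps_0$. Let $E$ be the constant sheaf on $Q$, which corresponds to the orbit of $(1,\dots,1)\in U$. Choose $p^0\perp K$ with $\beta p^0=\Re t$, and use the model $\C_{\{s\ge p^0\cdot x\}}$. On its microsupport $\tau=0$, and $F=-\frac12|\lambda|^2+O(\eps_0)$.

For small $\eps_0$ we get $E\in\cD^-_g$. Moreover, the points of this microsupport with $g+\phi\le0$ have $\Re F\le-a'$, for some $a'>0$. By Lemma~\ref{lem:tame}, the same bound holds on a model of $\tr^-_{g+\phi}E$. But $\Re F>-a'$ on the whole cotangent bundle of a neighbourhood of $x^0$. So $\tr^-_{g+\phi}E$ vanishes near $x^0$, and $E\notin\cD^-_{g+\phi}$.

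Thus $E$ is not orthogonal to $\cB(g,\phi)$. This block is invariant under $(\C^*)^n$, so its support is everything.
\end{proof}

\subsection{The large radius limit}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
For $\chi=0$ we take $\cB_0=\cM_0$ to be the block of Lemma~\ref{lem:support}. Let $\chi\ne0$, and consider the parameters
$$t=t_0+(\zeta+\mathrm i\theta)\chi .$$
Choose $t_0$ so that, for $\theta=0$ and every integer $\zeta$, the parameter is good and each critical point with $\Re F=0$ has $\la\sigma,\chi\ra=0$. The second condition is also generic, by Lemma~\ref{lem:critical}(3) and Sard's theorem applied to the strata of $\{(t,\sigma)\text{ critical}:\Re F=0\}$. At these critical points $|\lambda|=|\tau|$, so Lemma~\ref{lem:critical}(2) bounds their norm by some $A_0$ independent of $\zeta$.

Take the data \eqref{eq:central} for $t_0$, with $A>A_0+1$, and use the same functions $g,\phi$ of $(Y,\sigma)$ at the parameter $t$. By Lemma~\ref{lem:critical}(1), if $c$ is small then these cuts are flat for all large $\zeta$ and all $\theta$. Choose $P_0$, closed for $\theta=0$, with $\phi$ supported over $Q_{P_0}$. Let $k_1$ be given by Lemma~\ref{lem:restrict} for $P_0$. Then choose $P$ with the same two properties for all $0\le\theta\le2\pi(k_1+1)$. None of these choices depends on $\zeta$.

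We claim that for large $\zeta$, any critical point over $Q_{r(P)}$ at which $g$ or $g+\phi$ is sufficiently small satisfies
\begin{equation}\label{eq:movers}
\Re F>a\qquad\text{and}\qquad\la\tau,\chi\ra<0 .
\end{equation}
Take a sequence of counterexamples with $\zeta\to\infty$. If $\tau$ is bounded, then Lemma~\ref{lem:critical}(1) produces a point of $\Sigma_{t_0}$ on one of the cuts, contrary to the choice of $c$. If $\tau\to\infty$, then $\Re F\to\infty$ because $\lambda$ is bounded, and Lemma~\ref{lem:critical}(2) gives $\la\tau,\chi\ra<0$. This proves the claim.

Fix a large integer $\zeta$, perturb $c$ so that the cuts are regular at $\theta=0$, and let $\cM_\chi=\cB(g,\phi)$ at that parameter. By \eqref{eq:bounded} it lies in $\la P_0\ra$.

Increasing $\theta$ by $2\pi$ translates the whole construction by a lattice vector, so it tensors every category by $\chi$. By \eqref{eq:movers} and Lemma~\ref{lem:critical}(3), the critical values that meet the cuts do so with $d\Im F/d\theta>0$. By o-minimality there are finitely many such crossings. Up to a family that is regular over $Q_{r(P)}$, each one replaces $g-\eps$ by $g+\eps$. So Lemma~\ref{lem:cross} gives a chain
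$$\cM_\chi\otimes\chi\to\dots\to\cM_\chi .$$
Also, modulo objects vanishing on $P$, the category $\cD^-_{g+\phi}$ can only shrink as $\theta$ increases. Choose each $\eps$ small enough to work at all translates of its crossing time by $2\pi k$, for $0\le k\le k_1$. Then each $\cR\otimes\chi^k$ lies in the category $\cD^-_{g+\phi}$ at $\theta=0$, modulo objects vanishing on $P$. Hence it is right orthogonal to $\cM_\chi$. Since $\mathsf c(w)$ is built from the categories $\cR$, Lemma~\ref{lem:restrict} shows that $\cM_\chi$ is $\chi$-positive.

It remains to find $\cB_\chi$. Set $\theta=0$, and choose central data $a',\psi',c'$ at this parameter. By the choice of $A$, we can take $\psi'$ to be supported where $\psi=1$. Take $a'$ so small that no critical value has $0<|\Re F|\le a'$, and take $c'\ll c$. For $c'\le e\le c$ put
$$g_e=\Im F-e+(e-c')\psi,\qquad\phi'=2c'\psi' .$$
We have $g\le g_c\le g_c+\phi'\le g+\phi$, so $\cB_\chi=\cB(g_c,\phi')$ is contained in $\cM_\chi$. At the other end, $\cB(g_{c'},\phi')$ is central. Critical points with $\Re F=0$ and $|F|\le c$ have $\psi=1$, so they never lie on these cuts. Lemma~\ref{lem:cross} therefore links the two ends, and Lemmas~\ref{lem:linked} and~\ref{lem:support} finish the proof.
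\end{proof}

\section{The non-abelian side}\label{sect:nonabelian}

We return to a connected reductive group $G$ and a generic representation $V$ with trivial determinant. Fix $T\subset B\subset G$, with normalizer $N$, Weyl group $\Weyl$ and roots $\Phi$. Put
$$U=V\times(\g/\mathfrak t)^\vee\times T^*\C^\Phi .$$
The group $H=N\ltimes(\C^*)^\Phi$ acts on $U$, where $N$ acts on $\C^\Phi$ by permuting coordinates. We embed $T$ in $H$ as a normal subgroup by $t\mapsto(t,(\alpha(t))_\alpha)$. With this action $U$ satisfies the hypotheses of Section~\ref{sect:abelian}.

\begin{thm}\label{thm:transfer}
There is an operation $\cB\mapsto\cB^\sharp$ that takes symmetric decompositions of $\D([U/T])$, term by term, to decompositions of $\D(\mfX)$. It preserves inclusions, arrows, twists by characters of $G$, $\chi$-positivity and boundedness. If $\cB$ is $f$-torsion for some $f\in\C[V]^G$, then so is $\cB^\sharp$.
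\end{thm}

Throughout the construction we carry along the grading given by scaling $V$, without putting it in the notation.

\subsection{Quantization}

Let $A=U(\g)\ltimes\C[V]$, and let $A'$ be the Weyl algebra on generators $z_\alpha,\partial_\alpha$ for $\alpha\in\Phi$. Consider $H$-equivariant $A\otimes A'$-modules on which $\mathfrak t\subset A$ acts by the derivative of the action of $T\subset N$. Let $\cA$ be the category of projective modules induced from representations of $H$.

Give $\g$, $z_\alpha$ and $\partial_\alpha$ filtration degree one. Then $\Perf(\gr\cA)=\D([U/H])$. So by Lemma~\ref{lem:deform}, each symmetric decomposition induces a decomposition of $\Perf\cA$.

For $\mu\in M$ let $\Delta(\mu)=A\otimes_{U(\mathfrak b)}\C_\mu$, a Verma module tensored with $\C[V]$. Let $\delta$ be the tensor product of the simple modules $\C[\partial_\alpha]$ for $\alpha>0$ and $\C[z_\alpha]$ for $\alpha<0$, graded by the eigenvalues of the operators $z_\alpha\partial_\alpha$. Let $\cV\subset\Perf\cA$ be the full dg-subcategory of the modules
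$$\bigoplus_{w\in\Weyl}w\big(\Delta(\mu)\boxtimes\delta\big).$$

\begin{lem}\label{lem:vertex}
These decompositions of $\Perf\cA$ restrict to $\Perf\cV$.
\end{lem}
\begin{proof}
Let $E$ be a cohomology module of a component of an object of $\cV$. It inherits two properties. Firstly, the operators $\nu_\alpha=z_\alpha\partial_\alpha-\deg_\alpha$ act nilpotently, since their symmetric functions are central. Secondly, its characteristic variety lies in $V\times Z$, where $Z$ is the nullcone for $T$ in the other two factors of $U$. This is because $V\times Z$ is cut out by $T$-invariant functions, and so the decomposition at $\hbar=0$ preserves the objects supported there.

Forget the $\Weyl$-equivariance. By the first property, $E$ has a finite filtration with quotients $E'\boxtimes\delta'$, where $\delta'$ has a factor $\C[z_\alpha]$ or $\C[\partial_\alpha]$ for each root. By the second, the weights of these variables lie in an open half-space. So $\delta'=w\delta$ for some $w$, and we may assume that $w=1$. The second property now says that the positive root vectors act nilpotently on $\gr E'$. Hence in each $V$-degree the weights of $E'$ are bounded above, and $E'$ is $B$-integrable.

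The relative Koszul resolution of $E'$ has terms
$$A\otimes_{U(\mathfrak b)}\big(\wedge^j(V^\vee\oplus\g/\mathfrak b)\otimes E'\big).$$
So $E'$ lies in the localizing subcategory generated by the $\Delta(\mu)$. It is compact, so it lies in the thick subcategory that they generate. Finally, $E$ is a summand of $\bigoplus_wwE$.
\end{proof}

The purpose of the factor $\delta$ is to give $\cV$ a new grading. For a single variable, the two modules $\C[z]$ and $\C[\partial]$ have scalar endomorphisms, one $\mathrm{Ext}^1$ in each direction, and no other Ext groups. This category is formal for degree reasons. Its tensor power is therefore formal, compatibly with permutations.

It follows that $\Hom(\delta,w\delta)$ is one-dimensional, in degree $2\ell(w)$. Its generator is a product of even classes, one for each wall crossed, and $\Weyl$ permutes these classes without signs. Generators compose to generators when lengths add, and to zero otherwise. So the morphisms in $\cV$ are
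\begin{equation}\label{eq:nilcoxeter}
\bigoplus_w\Hom_{(A,T)}\big(\Delta(\mu),w\Delta(\mu')\big)[-2\ell(w)],
\end{equation}
and $\cV$ is graded by $\ell(w)$.

By Lemma~\ref{lem:rigid}, applied using the grading from $V$, our decompositions of $\Perf\cV$ respect the length grading. Let $\cV'$ be obtained from $\cV$ by replacing $[-2\ell(w)]$ with $[2\ell(w)]$ in \eqref{eq:nilcoxeter}. The two categories have the same graded modules, up to regrading. So we get graded decompositions of $\Perf\cV'$.

\subsection{The Bruhat filtration}

\begin{prop}\label{prop:bruhat}
There is a filtered dg-category $\cA_G$ with $\gr\cA_G\cong\cV'$ and $\Perf\cA_G=\D(\mfX)$.
\end{prop}
\begin{proof}
We use the formalism of strong group actions on categories \cite{Beraldo,BGO}. The category $\cC$ of $A$-modules carries a strong action of $G$. Its invariants $\cC^G$ are the quasi-coherent sheaves on $\mfX$, and $\cC^T$ is the derived category of $(A,T)$-modules. The forgetful functor $\cC^B\to\cC^T$ is fully faithful, with a right adjoint $\Av$. Endofunctors of $\cC^B$ that are natural in $\cC$ form the Hecke category of D-modules on $B\backslash G/B$.

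Since $G/B$ is proper, $\cC^G\to\cC^B$ has a left adjoint $I$. The resulting monad is convolution with the dualizing complex $\omega$ of $G/B$. We have $\Hom(I\Delta(\mu),E)=\Hom_B(\C_\mu,E)$. So by Borel--Weil--Bott, $I\Delta(\mu)$ is zero or a shift of the bundle attached to an irreducible representation, and every irreducible occurs. Let $\cA_G$ be the category of these objects. It generates $\D(\mfX)$, and its morphisms are $\Hom(\Delta(\mu),\omega\star\Delta(\mu'))$.

Filter $G/B$ by the closed unions of Schubert cells of dimension at most $k$. Convolution respects this filtration, so their dualizing complexes make $\omega$ into a filtered algebra. The associated graded algebra is
$$\gr\omega=\bigoplus_wJ_w,\qquad J_w=j_{w*}\omega_{BwB/B},$$
and $J_w$ acts as $\Av\circ\,w\,[2\ell(w)]$. This filters $\cA_G$, and $\gr\cA_G$ has the same morphism complexes as $\cV'$.

We must also compare the compositions. The construction of $\cV'$ makes sense for any $\cC$: we tensor an object of $\cC^B$ with $\delta$, induce to $\Weyl$-equivariant objects, and regrade. Its monad is thus a second graded algebra structure on $\bigoplus J_w$ in the Hecke category.

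Suppose that $\sum\ell(w_i)=\ell(w)$. If $w_1\cdots w_k=w$ then $J_{w_1}\star\dots\star J_{w_k}=J_w$, and its endomorphisms are $H^*(BT)$. Otherwise the convolution vanishes on the cell of $w$, so it has no maps to $J_w$. In both cases there are no maps of negative degree. Hence a graded algebra structure is determined by its binary products, with no higher homotopies. For both of our structures these are the isomorphisms $J_w\star J_{w'}\cong J_{ww'}$ induced by $BwB\times^BBw'B\cong Bww'B$, when lengths add, and zero otherwise. So the two structures agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Apply Lemma~\ref{lem:deform} to $\cA_G$ and to our decompositions of $\Perf\cV'$. This defines $\cB^\sharp$. At every stage the new component depends only on the old one, so inclusions and arrows are preserved. Every stage is linear over $\C[V]^G$ and commutes with characters of $G$. The triangles attached to arrows commute with reduction modulo $\hbar$, so parts (1) and (2) of Lemma~\ref{lem:deform} preserve positivity and torsion.

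Finally, suppose that $\cB\subset\la P\ra$. Let $\bar\Delta(\mu)$ be the ordinary Verma module, with $V^\vee$ acting by zero. It is a finite complex of modules $\Delta(\mu')$, so it gives an object at each stage. If $\mu$ is antidominant and large, then $\gr(\bar\Delta(\mu)\boxtimes\delta)$ has no weights in the $\Weyl$-orbit of $P$, and is right orthogonal to $\cB$. By Lemma~\ref{lem:deform}(1), $I\bar\Delta(\mu)$ is right orthogonal to $\cB^\sharp$. Up to shift, these objects include all but finitely many of the simple sheaves at the origin of $\mfX$. So the minimal resolutions of the graded objects of $\cB^\sharp$ involve only a fixed finite set of representations.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:windows}]
Put $\cG_\chi=\cB_\chi^\sharp$. These blocks are linked, which proves (1). Also $\cG_\chi\subset\cM_\chi^\sharp$, which is bounded and $\chi$-positive. So restriction to $X_\chi$ is fully faithful, by Lemma~\ref{lem:restrict}.

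Next we find the right adjoint. By \cite[Thm.~1.5.1]{SVdB}, every finite set of representations lies in a finite set $P$ whose bundles have an endomorphism algebra of finite global dimension. Choose such a $P$ with $\cG_\chi\subset\la P\ra$, and let $q\colon\la P\ra\to\cG_\chi$ be the projection onto the block. For $E\in\D(X_\chi)$, the functor $\Hom_{X_\chi}(q(-),E)$ takes values that are finitely generated over $\C[V]^G$, so it is represented by some $E'\in\la P\ra$. On $\cG_\chi$, the functor $\Hom_{X_\chi}(-,E)$ is then a retract of $\Hom(-,qE')$. So it is representable, which proves (2).

Let $Y=\operatorname{Spec}\C[V]^G$, and choose an invariant $f\ne0$ such that $V_f\to Y_f$ is a $G$-torsor. Then $[U_f/T]$ is a smooth connected affine variety, so its derived category has no non-trivial decompositions. By Theorem~\ref{thm:abelian}(1), $\cB_\chi$ is not $f$-torsion, so the two components beside it are. The same therefore holds for the two components beside $\cG_\chi$. Hence $\cG_\chi$ generates the derived category of $Y_f$, and its orthogonal $\cG_\chi^\perp\subset\D(X_\chi)$ is $f$-torsion.

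For (3) we adapt an argument of Kawatani and Okawa \cite{KO}. Take a vector bundle $E$ on $X_\chi$, with its triangle
$$E'\to E\to E''\xrightarrow{\ \epsilon\ }E'[1],\qquad E'\in\cG_\chi,\quad E''\in\cG_\chi^\perp .$$
The objects $E''$ generate $\cG_\chi^\perp$. Let $x\in X^s_\chi$ be a closed point, with image $y\in Y$, and let $d=\dim Y$. Since $V$ is generic, the volume form of $\mfX$ generates the canonical sheaf of $Y$. GIT quotients of $V$ have rational singularities, so $\mathrm R\Gamma(X_\chi,\cO)=\C[Y]$. By the compatibility of residues with the trace map of $\bar X\to Y$, the residue $H^d_x(\cO)\to\C$ factors through $H^d_y(\cO_Y)$.

Now take any $\epsilon'\colon E'[1]\to\Gamma_xE''[d]$. It becomes zero when we pass from local cohomology at $x$ to local cohomology over $y$, because $\Hom(E',E'')=0$. So the trace of $\epsilon'\epsilon$ has zero residue. By local duality on the orbifold $X^s_\chi$, the map $\epsilon$ vanishes near $x$. Thus near $x$ the torsion object $E''$ is a summand of a vector bundle, and it must be zero.
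\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace $V$ by $V\oplus L\oplus L^\vee$, where $L$ is a sum of many copies of a faithful representation. Give $L^\vee$ R-charge $2$, and add the natural pairing to $W$. The new representation is generic and has trivial determinant. The critical locus is unchanged, and it is still stable in both phases. By Kn\"orrer periodicity \cite{Hirano} the categories $\D(X_{\chi_i},W)$ are unchanged too. So we may assume that $V$ is generic.

All of our decompositions are linear over $\C[W]$, and they are invariant under the R-charge by Lemma~\ref{lem:rigid}. Passing to matrix factorizations is functorial for such categories, and preserves decompositions \cite{Preygel,HLP}. So
$$\D(X_{\chi_i},W)=\big\la\mathrm{MF}(\cG_{\chi_i}^\perp,W),\ \mathrm{MF}(\cG_{\chi_i},W)\big\ra .$$
By Theorem~\ref{thm:windows}(3), objects of the first component vanish near the critical locus, so they are zero. By Theorem~\ref{thm:windows}(1), the second component is independent of $i$.
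\end{proof}

\begin{rem}
We end with some comments on the scope of the argument.
\begin{itemize}
\item If some phase $X_{\chi_1}$ of a generic representation is an orbifold, then $\cG_{\chi_1}\cong\D(X_{\chi_1})$, and this category embeds into the derived category of every other phase. This extends the embedding of \cite[\S4]{ADS} to all models. We have not compared our window with theirs.
\item Our windows are not explicit, and we do not claim that they are generated by vector bundles. Identifying a strongly coupled phase with a variety, as is done for the Pfaffian in \cite[\S5]{ADS}, remains a separate problem.
\item We used the linearity of $V$ to write down $F_t$, and the connectedness of $G$ in Section~\ref{sect:nonabelian}. The Bondal--Orlov--Kawamata conjecture for arbitrary flops is not addressed here.
\end{itemize}
\end{rem}

\end{document}
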